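\documentclass[10pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\para}[1]{\par\medskip\refstepcounter{subsection}%
  \noindent\textbf{\thesubsection. #1} --- }
\newcommand{\A}{\mathbb A}\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}\newcommand{\fz}{\mathfrak z}
\newcommand{\dd}{\mathbf d}\newcommand{\nn}{\mathbf n}
\newcommand{\Y}{\mathcal Y}\newcommand{\N}{\mathcal N}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\hol}{hol}\DeclareMathOperator{\sym}{sym}
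\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\End}{End}

\title{On the fine geometric expansion of the relative trace formula\\
for symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a fine expansion of the geometric side of the relative trace formula
for every symmetric space over a number field, and for every cyclically graded
reductive Lie algebra. The test function is any smooth function of compact
support. Each term is expressed through finitely many Laurent coefficients of
zeta integrals of prehomogeneous vector spaces. The main step replaces the
nilpotent cone by finitely many linear subspaces, indexed by the vertices of a
hyperplane arrangement.
\end{abstract}

\tableofcontents

\section{Introduction}

\para{The problem.}\label{S:problem}
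Let $F$ be a number field and $\A$ its ring of adeles. Let $G\subset SL(V)$ be
an algebraic group over $F$, with reductive identity component and Lie algebra
$\fg$. We consider two situations.
\begin{itemize}
\item[(a)] $\theta$ is an involution of $G$, and
$X=\{x\in G\mid\theta(x)=x^{-1}\}$. We write $\fg=\fg_0\oplus\fg_1$ for the
eigenspace decomposition.
\item[(b)] $\theta$ is an action of $\mu_m$ on $G$, with grading
$\fg=\bigoplus_{i\bmod m}\fg_i$, and $X=\fg_1$.
\end{itemize}
The identity component $H$ of $G^\theta$ acts on $X$ by conjugation. Put
$[H]=H(F)\backslash H(\A)$. For $f\in C_c^\infty(X(\A))$, the integral
\begin{equation}\label{eq:div}
\int_{[H]}\ \sum_{x\in X(F)}f(h^{-1}xh)\,dh
\end{equation}
is, in case (a), the geometric side of Jacquet's relative trace formula for
$H\backslash G/H$. Case (b) contains its infinitesimal variant. Since $G$ may
be disconnected, the ordinary and twisted trace formulas are included.

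The integral \eqref{eq:div} usually diverges. A \emph{coarse} expansion
regularizes it and sorts the terms by the semisimple part of $x$. A
\emph{fine} expansion must also express each of these terms by integrals
attached to orbits.

For a group acting on itself, Arthur obtained a fine expansion
\cite{Ar2,Ar3} with undetermined global coefficients. Hoffmann \cite{Ho}
proposed to express the unipotent terms by zeta functions of prehomogeneous
vector spaces. This was done for $Sp(4)$ in \cite{HW} and for the subregular
class of $G_2$ in \cite{FHW}. Finis and Lapid \cite{FL} studied the
convergence of these zeta functions, and Chaudouard \cite{Ch2} has computed all
the coefficients for $GL(n)$.

Less is known for other symmetric spaces. Levy \cite{Le} analysed truncated
theta integrals of arbitrary representations. Sakellaridis \cite{Sa} defined
invariant regularized terms in the absence of critical exponents. For the
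Guo--Jacquet pairs, Li \cite{Li} and Chaudouard--Li \cite{CL} established
coarse expansions, with weighted orbital integrals for the regular semisimple
terms and a semisimple descent. Chaudouard \cite{Ch1} expanded the unipotent
term for one family of these pairs and a restricted class of test functions. To
our knowledge, no fine expansion has been available for a general symmetric
space. We give one here.

\para{Truncation.}
Let $\widehat H$ be a connected reductive group containing $H$, for instance
$H$ or $G^\circ$. Let $\Lambda^\tau$, for large $\tau\in\R$, be Arthur's
truncation function on $[\widehat H]$, taken along a generic ray and completed
by a cutoff in the central directions (cf.\ \S\ref{S:trunc}). For a semisimple
$\gamma\in X(F)$ put
$$I^\tau_\gamma(f)=\int_{[H]}\Lambda^\tau(h)\sum_x f(h^{-1}xh)\,dh,$$
where $x$ runs over the elements of $X(F)$ whose semisimple part is
$H(F)$-conjugate to $\gamma$. We say that a function $I(\tau)$ \emph{has an
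expansion} if, for every $N$,
$$I(\tau)=\sum_c e^{c\tau}Q_c(\tau)+O(e^{-N\tau})\qquad(\tau\to+\infty),$$
with finitely many real $c$ and polynomials $Q_c$. The $Q_c$ are unique, and
$Q_0$ is called the \emph{polynomial part}.

\begin{theorem}[cf.\ Theorem \ref{T:fine}]
Only finitely many classes $\gamma$ contribute for a given $f$, and each
$I_\gamma^\tau(f)$ has an expansion.
\end{theorem}

For linear actions this is close to Levy's results. Our object is the
polynomial part $J_\gamma^\tau(f)$. For a semisimple group acting on itself and
$\gamma=1$, it is Arthur's unipotent term \cite{Ar2}. For a general symmetric
space, positive exponents $c$ occur.

\para{The fine expansion.}\label{S:faces}
Let $S$ be the connected centralizer of $\gamma$ in $H$, and $W$ the
centralizer of $\gamma$ in $\fg_1$. For nilpotent $Y\in W(\A)$ put
$$f_\gamma^g(Y)=f(g^{-1}\gamma\exp(Y)g)\ \text{ in case (a)},\qquad
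f_\gamma^g(Y)=f(g^{-1}(\gamma+Y)g)\ \text{ in case (b)}.$$
Let $\fa_0$ be the real cocharacter space of a maximal split torus of $S$.
Consider the hyperplanes $\alpha=0$ and $w=1$, for the roots $\alpha$ of $S$
and the weights $w$ of $W$. They cut the closed positive chamber into finitely
many relatively open \emph{faces} $\xi$.

A face defines a standard parabolic subgroup $L_\xi N_\xi$ of $S$. Let $W_\xi$
and $W_\xi^+$ be the sums of the weight spaces with $w=1$ and $w>1$ on $\xi$.
For a function $\ph$ on $W(\A)$ put
$$\ph_\xi(x)=\int_{W_\xi^+(\A)}\ph(x+x')\,dx'\quad(x\in W_\xi(\A)),\qquad
\chi_\xi=\det W_\xi^+-\det\Lie N_\xi .$$
Characters are written additively. We call $\xi$ \emph{critical} if $\chi_\xi$
is constant on $\xi$. Let $\beta_\xi$ be the point of the affine span of $\xi$
nearest to $0$. We call $\xi$ \emph{regular} if $W_\xi=0$ or if there is an
$\mathfrak{sl}_2$-triple $(x,2\beta_\xi,y)$ with $x\in W_\xi$.

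For a regular face, $(L_\xi,W_\xi)$ is a prehomogeneous vector space with
reductive generic stabilizers. In \S\ref{S:zeta} we attach to its open orbit
zeta integrals $\zeta_\xi(\ph,s;p)$, where $p$ is a polynomial in the
logarithms of the characters of $L_\xi$. They are Mellin transforms of finite
sums of weighted orbital integrals, in the manner of Shintani's adjusted zeta
function \cite{Sh}. We prove that they are meromorphic on $\C$. Write
$\zeta_\xi^{[n]}$ for the coefficient of $s^n$ at $s=0$.

\begin{theorem}[cf.\ Theorem \ref{T:fine}]\label{T:intro}
We have
\begin{equation}\label{eq:fine}
J_\gamma^\tau(f)=\frac1{\iota(\gamma)}\sum_{\xi,n,p}\
\int_{S(\A)\backslash H(\A)}\int_{K}
c_{\xi,n,p}\big(\tau,d(ky)\big)\,
\zeta_\xi^{[n]}\big((f_\gamma^{ky})_\xi;p\big)\,dk\,dy .
\end{equation}
The sum is finite and involves only critical regular faces. The $c_{\xi,n,p}$
are polynomials, computed by a finite recursion from the roots, the weights, a
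scalar product on $\fa_0$ and the truncation data.
\end{theorem}

Here $K$ is a maximal compact subgroup of $S(\A)$, and $\iota(\gamma)$ is the
index of $S(F)$ in the centralizer of $\gamma$ in $H(F)$. The vector $d(g)$
collects the Iwasawa coordinates of $g$ that enter Arthur's weights. The space
$W_\xi+W_\xi^+$ meets one nilpotent orbit in a dense subset, as in
Lusztig--Spaltenstein induction \cite{LS}. Grouping the faces accordingly
makes \eqref{eq:fine} a sum over geometric orbits.

\para{The vertex formula.}
The proof uses a regularized theta integral $j$, defined in \S\ref{S:results}
for any representation. Its main property does not involve a grading.

\begin{theorem}[cf.\ Theorem \ref{T:vertex}]
Let a connected reductive group $S$ act linearly on $W$, with finitely many
geometric orbits in the null cone. The regularized theta integral of $\ph$ over
the null cone is the sum, over the vertices $v$ of the above arrangement, of the
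regularized theta integrals of the linear spaces $(L_v,W_v,\chi_v)$ at the
descents of the $K$-average of $\ph$.
\end{theorem}

To prove this we dilate $\ph$. The mass of the theta series then escapes along
the rays through the vertices, which gives an asymptotic formula. On the other
hand, finiteness of orbits forces $j$ to be an exponential polynomial in the
dilation parameter. So the asymptotic formula is exact.

Several ingredients come from earlier work. The asymptotics of theta series
along the cones cut out by weights appear in \cite{Le,Sa}. Our regularization
uses the projection of Berline--Vergne \cite{BV} and Guo--Paycha--Zhang
\cite{GPZ}, and Proposition \ref{P:symbol} is an analogue of the local
Euler--Maclaurin formula of \cite{BV}. Homogeneity of nilpotent terms was used
by Matz \cite{Ma} to continue zeta functions, and is proved in a special case
in \cite{Ch1}.

\para{Scope.}
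We do not treat the spectral side. The coefficients $c_{\xi,n,p}$ are given by
a recursion and not by a closed formula. The individual terms of
\eqref{eq:fine} depend on auxiliary choices. The zeta integrals are global
objects, and we do not evaluate them in terms of $L$-functions.

\para{Plan of the article.}
Section \ref{sec:comb} is convex geometry, and Section \ref{sec:aux} collects
facts from reduction theory. Truncated theta integrals are expanded in Section
\ref{sec:asym}, and the vertex formula is proved in Section \ref{sec:vertex}.
Section \ref{sec:zeta} converts its terms into zeta integrals. Section
\ref{sec:fine} concludes by semisimple descent and gives an example.

\section{Combinatorics of conical measures}\label{sec:comb}

\para{Notation.}
Let $\fa$ be a Euclidean space with a $\Q$-structure for which the scalar
product is rational. Subspaces, polyhedral cones and exponents $\chi\in\fa^*$
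are rational. Polyhedral cones are relatively open and carry the Euclidean
measure. For a formal power series $g$ on $\fa^*$ and a polynomial $v$ on
$\fa$, put $\la g,v\ra=(g(\partial)v)(0)$.

\para{The holomorphic part of a germ.}
Consider germs $g/Q$ at $0\in\fa_\C^*$, where $g$ is holomorphic and $Q$ is a
product of forms $\la\lambda,r\ra$ with $0\ne r\in\fa_\Q$. Such a germ is
\emph{polar} if $Q$ is not constant, its distinct vectors $r$ are linearly
independent, and $g$ depends only on the restriction of $\lambda$ to their
orthogonal complement.

By \cite{GPZ} (see also \cite{BV}), the space of these germs is the direct sum
of the holomorphic germs and the span of the polar germs. Moreover, $g/Q$ can
be decomposed using polar germs whose vectors occur in $Q$. Let $\hol$ be the
projection on holomorphic germs. It respects homogeneous components, and we
obtain two properties.
\begin{itemize}
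\item[(H1)] For fixed $Q$, each Taylor coefficient of $\hol(g/Q)$ is a fixed
finite linear combination of Taylor coefficients of $g$.
\item[(H2)] If $r$ is orthogonal to the vectors of $Q$, then
$\hol(\la\lambda,r\ra g/Q)=\la\lambda,r\ra\hol(g/Q)$.
\end{itemize}

\para{Conical measures.}
A complex measure $\nu$ is \emph{negligible on} $U\subset\fa$ if
$\int_Ue^{N|Z|}d|\nu|(Z)<\infty$ for all $N$. If $U=\fa$ we just say
\emph{negligible}. Its Laplace transform
$\hat\nu(\lambda)=\int e^{\la\lambda,Z\ra}d\nu(Z)$ is then entire.

Let $\kappa$ be a simplicial cone, possibly zero, with generators $r$ of
covolume $c_\kappa$. Let $E_{\kappa,\chi}$ be the measure $e^{\chi(Z)}dZ$ on
$\kappa$, and put
$$\hat E_{\kappa,\chi}(\lambda)=c_\kappa\prod_r(-\la\lambda+\chi,r\ra)^{-1}.$$
We omit $\chi$ when it is zero. A measure is \emph{conical} if it is a finite
sum $\mu=\sum\nu_i*E_{\kappa_i,\chi_i}$ with $\nu_i$ negligible. We put
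$R(\mu)=\sum\hat\nu_i\hat E_{\kappa_i,\chi_i}$.

The letter $D$ will denote a product of operators $\partial_r-c$, regarded also
as a polynomial on $\fa^*$. The operator $\prod_r(\partial_r-\chi(r))$ sends
$E_{\kappa,\chi}$ to $c_\kappa\delta_0$. So for a suitable $D$, the
distribution $D\mu$ is a finite sum of derivatives of negligible measures, and
\begin{equation}\label{eq:Laplace}
\widehat{D\mu}(\lambda)=D(-\lambda)R(\mu)(\lambda).
\end{equation}
Hence $R(\mu)$ depends only on $\mu$. By applying further factors, we see that
\eqref{eq:Laplace} holds for any $D$, on any open set where the left side
converges. In particular $R(\mu)=0$ if some $\partial_r-c$ annihilates $\mu$.

\para{Integration over large polytopes.}
Consider finitely many rational linear forms $\ell_\pi$ and real numbers
$t_\pi$. Put
$$\Pi(\tau,b)=\{Z\in\fa\mid \ell_\pi(Z)+b_\pi\le\tau t_\pi
\text{ for all }\pi\}.$$
An index $\pi$ is \emph{active} at $Z\in\Pi(1,0)$ if $\ell_\pi(Z)=t_\pi$. The
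family is \emph{generic} if $\Pi(1,0)$ is compact and, at each of its points,
the active $t_\pi$ are linearly independent over $\Q$. This property passes to
rational subspaces.

For a generic family, the forms active at $Z$ are independent on every rational
subspace containing $Z$. Indeed, a rational relation between them would give
one between the $t_\pi$. Therefore, for a simplicial cone $\kappa$, the
polytope $\bar\kappa\cap(\Pi(\tau,b)-Y)$ is simple and of constant
combinatorial type when $|b|,|Y|\le\epsilon\tau$. For a polynomial $p$, the
integral
$$v_\kappa(p;\tau,b)(Y)=\int_\kappa(p\mathbf 1_{\Pi(\tau,b)})(Y+Z)\,dZ$$
is in that range a polynomial in $(\tau,b,Y)$. From now on $v_\kappa$ denotes
this polynomial.

Given $\mu=\nu*E_{\kappa,\chi}$, let $\kappa^0$ be the face generated by the
$r$ with $\chi(r)=0$. Write $R(\mu)=g\hat E_{\kappa^0}$. The function $g$ is
holomorphic at $0$.

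\begin{lemma}\label{L:polytope}
For a generic family, $\int_{\Pi(\tau,b)}p\,d\mu$ has an expansion, uniformly
for bounded $b$. Its polynomial part is $\la g,v_{\kappa^0}(p;\tau,b)\ra$.
\end{lemma}

\begin{proof}
The integral is $\int\Phi\,d\nu$, where
$\Phi(Y)=\int_\kappa e^{\chi(Z)}(p\mathbf 1_{\Pi(\tau,b)})(Y+Z)\,dZ$. Suppose
$|Y|\le\epsilon\tau$. Apply Brion's formula \cite{Br}, differentiated in the
exponent to account for $p$, and take its constant term at $\chi$ along a
generic line. This writes $\Phi$ as a sum, over the vertices $Z_i$ of our
polytope, of $e^{\chi(Z_i)}$ times a polynomial in $(\tau,b,Y)$.

If $Z_i$ lies in the face $\kappa'$ of $\kappa$, the active forms are a basis
of the dual of the span of $\kappa'$. On that span $\chi=\sum q_\pi\ell_\pi$
with $q_\pi\in\Q$, so
$$\chi(Z_i)=\sum q_\pi\big(\tau t_\pi-b_\pi-\ell_\pi(Y)\big).$$
Either all $q_\pi$ vanish, or the coefficient of $\tau$ is nonzero. Thus the
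part $\Phi_0$ of $\Phi$ with zero exponent in $\tau$ is a polynomial in $Y$
too.

The operator $\prod_{\chi(r)\ne0}(-\partial_r-\chi(r))$ sends $\Phi$ to
$(c_\kappa/c_{\kappa^0})v_{\kappa^0}$. It therefore sends $\Phi_0$ to the same
polynomial. As it is invertible on polynomials,
$\int\Phi_0\,d\nu=\la\hat\nu,\Phi_0\ra=\la g,v_{\kappa^0}\ra$.

Finally, $\Phi$ and each term of its expression are $O(e^{A(\tau+|Y|)})$ for
some $A$. So the region $|Y|>\epsilon\tau$ contributes $O(e^{-N\tau})$.
\end{proof}

\para{Symbols.}
Write $g\cdot E_\kappa$ for $g(-\partial)E_\kappa$, a formal series of
homogeneous distributions. With the notation above, the \emph{symbol} of
$\mu=\sum\nu_i*E_{\kappa_i,\chi_i}$ is
$$\sym(\mu)=\sum g_i\cdot E_{\kappa_i^0}.$$

\begin{lemma}\label{L:local}
If $\mu$ is negligible on an open cone $U$, then $\sym(\mu)$ vanishes on $U$.
In particular, $\sym(\mu)$ depends only on $\mu$.
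\end{lemma}

\begin{proof}
Take a small generic box $\Pi\subset U$ around a given point. Then
$\int_{\tau\Pi}p\,d\mu$ has zero polynomial part for every $p$. Let $g_{i,n}$
be the component of $g_i$ of degree $n+\dim\kappa_i^0$. For smooth $\psi$ put
$$T_n(\psi)=\sum_i g_{i,n}(\partial_Y)
\int_{\kappa_i^0}(\psi\mathbf 1_\Pi)(Y+Z)\,dZ\,\Big|_{Y=0}.$$
By genericity this is a distribution of compact support. For homogeneous $p$,
Lemma \ref{L:polytope} gives $\sum_n\tau^{\deg p-n}T_n(p)=0$. So $T_n$ kills
all polynomials, and hence vanishes. Inside $\Pi$, the $T_n$ are the
homogeneous components of $\sym(\mu)$.
\end{proof}

Symbols are compatible with products of measures on orthogonal subspaces. The
symbol of Lebesgue measure is itself. The symbol of $e^{\chi(Z)}dZ$ is zero for
$\chi\ne0$, because on a line the two half-lines give opposite terms. Finally,
a relation $\sum g_i\cdot E_{\kappa_i}=0$ implies
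$\sum g_i\hat E_{\kappa_i}=0$ degree by degree, by the argument used for
\eqref{eq:Laplace}.

\section{Some auxiliary results}\label{sec:aux}

\para{Reduction theory.}\label{S:red}
Let $S$ be a connected reductive group over $F$. Fix a maximal split torus
$A_0$, a minimal parabolic subgroup containing it, and a maximal compact
subgroup $K$ in good position. Give $\fa_0=X_*(A_0)\otimes\R$ a rational scalar
product invariant under the Weyl group. We use the notation of \cite{Ar1},
except that the Harish-Chandra map is written $\log_M:M(\A)\to\fa_M$. Put
$K_M=K\cap M(\A)$ and $[M]^1=M(F)\backslash\ker\log_M$.

For $u\in\R$, let $e^u$ also denote the archimedean idele with equal positive
components and absolute value $e^u$. For $Z\in\fa_0$, define
$e^Z\in A_0(\A)$ by $w(e^Z)=e^{w(Z)}$. Give volume $1$ to $K_M$ and to $[N]$
for unipotent groups $N$, including vector spaces. Normalize the measures on
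standard Levi subgroups by the Iwasawa decomposition.

Fix a sufficiently regular dominant $T_0$, and let $L$ be a standard Levi
subgroup. By \cite[Lemma 6.4]{Ar1}, $[L]$ is the disjoint union of
\emph{strata} indexed by the standard parabolic subgroups $Q=M_QN_Q$ of $L$.
The $Q$-stratum is the set of $nmk\in Q(F)\backslash L(\A)$ for which
$$\varepsilon_Q(m):=F^Q(m,T_0)\,\tau_Q^L(\log_{M_Q}m-T_0)=1 .$$
Here $F^Q(\cdot,T_0)$ is invariant under $e^{\fa_Q}$ and is the characteristic
function of a relatively compact subset of $[M_Q]^1$. The function $\tau_Q^L$
is the characteristic function of the open chamber.

On this stratum $Z=\log_{M_Q}m$ is positive on the roots of $N_Q$, so
conjugation by $e^{-Z}$ contracts $N_Q$. Hence, modulo $Q(F)$,
\begin{equation}\label{eq:Siegel}
nmk=e^Z\omega,\qquad\text{with $\omega$ in a fixed compact set.}
\end{equation}

\para{Poisson summation.}
Let $W$ be a representation of $L$. For $\ph\in\mathcal S(W(\A))$ put
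$\ph^g(x)=\ph(g^{-1}x)$ and $\ph^{[u]}(x)=\ph(e^ux)$. A set of Schwartz
functions is \emph{bounded} if the finite components lie in a
finite-dimensional space and the archimedean components are bounded.

\begin{lemma}\label{L:Poisson}
Let $W=W^-\oplus W^0\oplus W^+$ be a decomposition into sums of weight spaces.
Let $\Y\subset W$ satisfy $\Y\cap(W^0+W^+)=(\Y\cap W^0)+W^+$. Let $\rho\ge0$,
and suppose that $w(Z)-u\ge\rho$ on $W^+$ and $w(Z)-u\le-\rho$ on $W^-$. Then
$$\sum_{x\in\Y(F)}\ph(e^ue^{-Z}x)-\sum_{x\in(\Y\cap W^0)(F)}\int_{W^+(\A)}
\ph\big(e^ue^{-Z}(x+x')\big)dx'=O\big(e^{-N\rho+A(|Z|+|u|)}\big)$$
for all $N$, with $A$ independent of $N$. For a fixed finite component, the
implied constant is an archimedean Schwartz seminorm of $\ph$ whose order
depends only on $N$ and $W$.
\end{lemma}

\begin{proof}
The sums run over a lattice in $W(F_\infty)$. A nonzero component in $W^-$ is
dilated by a factor at least $e^{\rho/[F:\Q]}$, so the terms having such a
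component satisfy the bound. For the other terms apply Poisson summation on
$W^+$. The zero frequency gives the integral, and the other frequencies are
dilated by at least the same factor. The Jacobians and the sums in the
remaining variables cost $e^{A(|Z|+|u|)}$.
\end{proof}

\para{The truncation function.}\label{S:trunc}
Let $\widehat H\supset S$ be connected reductive, with its own minimal
parabolic and maximal compact subgroups. Make a list of pairs $(P_i,\varpi_i)$.
It consists of the standard maximal parabolic subgroups with their fundamental
weights, and of the pairs $(\widehat H,\pm\chi)$ with $\chi$ in a basis of
$X^*(\widehat H)$. Choose positive numbers $t_i$, linearly independent over
$\Q$. We require that the point $T_1$ on which the fundamental weights take the
values $t_i$ be dominant and regular.

For $\pi=(i,\delta)$ with $\delta\in P_i(F)\backslash\widehat H(F)$, put
$$P_\pi=\delta^{-1}P_i\delta,\qquad t_\pi=t_i,\qquad
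d_\pi(g)=\la\varpi_i,\log_{P_i}(\delta g)\ra .$$
Let $\varpi_\pi$ be the character of $P_\pi$ deduced from $\varpi_i$. Then
$d_\pi(pg)=\log|\varpi_\pi(p)|+d_\pi(g)$ for $p\in P_\pi(\A)$. We define
$\Lambda^\tau$ to be the characteristic function of the set where
$d_\pi\le\tau t_\pi$ for all $\pi$.

Choose a maximal split torus $\widehat A\supset A_0$ of $\widehat H$. Let
$\mathcal P$ be the finite set of $\pi$ with $P_\pi\supset\widehat A$, and put
$d(g)=(d_\pi(g))_{\pi\in\mathcal P}$. The forms $\varpi_\pi$, for
$\pi\in\mathcal P$, define polytopes $\Pi(\tau,b)$ in
$X_*(\widehat A)\otimes\R\supset\fa_0$.

The polytope $\Pi(1,0)$ is the product of a box and the convex hull of the Weyl
orbit of $T_1$. Facets through a common point have distinct indices $i$, so the
family is generic. The roots of the unipotent radical of $P_\pi$ are positive
at the vertices of the facet $\pi$. Therefore
\begin{equation}\label{eq:facet}
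\text{these roots are positive on the whole facet $\pi$.}
\end{equation}

\begin{lemma}\label{L:trunc}
Let $y$ lie in a compact subset of $\widehat H(\A)$, and let $\tau$ be large.
For every $l=nmk$ in the $Q$-stratum of $L$,
$$\Lambda^\tau(ly)=\mathbf 1_{\Pi(\tau,d(ky))}(\log_{M_Q}m).$$
\end{lemma}

\begin{proof}
By \eqref{eq:Siegel} we may assume $ly=e^Z\omega$, with $Z=\log_{M_Q}m$ and
$\omega$ bounded. For $\pi\in\mathcal P$ we have
$d_\pi(ly)=\varpi_\pi(Z)+O(1)$ and $d_\pi(ky)=O(1)$. Take a large constant $c$.
Both sides vanish unless $\varpi_\pi(Z)\le\tau t_\pi+c$ for all
$\pi\in\mathcal P$, so assume this.

Call $\pi\in\mathcal P$ \emph{near} if $\varpi_\pi(Z)\ge\tau t_\pi-c$. If $\pi$
is not near, its inequality holds on both sides. If it is near, then by
\eqref{eq:facet} the roots of the radical of $P_\pi$ are at least
$\epsilon\tau$ on $Z$. So $P_\pi$ contains the parabolic subgroup defined by
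$Z$, and hence contains $Q$. This gives $d_\pi(ly)=\varpi_\pi(Z)+d_\pi(ky)$,
and the two inequalities are the same.

It remains to show that $d_\pi(ly)>\tau t_\pi$ forces $\pi\in\mathcal P$. We
may assume that $P_\pi$ is proper. Take an irreducible representation over $F$
with highest weight $a\varpi_i$, $a>0$, and an $F$-vector $v$ spanning the line
stabilized by $P_\pi$. For an adelic height,
$a\,d_\pi(g)=-\log\|g^{-1}v\|+O(1)$, uniformly in $\pi$. By the product
formula,
$$d_\pi(ly)\le\eta(Z)+O(1)$$
for every weight $a\eta$ of $\widehat A$ occurring in $v$. Each such $\eta$ is
in the convex hull of the $\varpi_{\pi'}$ with $\pi'\in\mathcal P$ of index
$i$. So one of these $\pi'$ is near, and $\eta(Z)\ge\varpi_{\pi'}(Z)-2c$ for
all the $\eta$ occurring.

Every weight other than $a\varpi_{\pi'}$ is obtained from it by subtracting a
nonempty sum of roots of the radical of $P_{\pi'}$. These roots are at least
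$\epsilon\tau$ on $Z$. Hence $v$ lies in the line of weight $a\varpi_{\pi'}$,
and $\pi=\pi'$.
\end{proof}

\para{Closed orbits.}
The following facts are standard.

\begin{lemma}\label{L:closed}
Let $S$ act linearly, let $\mathcal O$ be an $F$-variety which is a finite
union of closed geometric orbits, and let $\Omega\subset\mathcal O(\A)$ be
compact. Only finitely many $S(F)$-orbits of points $x\in\mathcal O(F)$ have an
adelic orbit meeting $\Omega$. For each of them, the set
$\{y\mid y^{-1}x\in\Omega\}$ is relatively compact in
$S_x^\circ(\A)\backslash S(\A)$.
\end{lemma}

\begin{proof}
By finiteness of the class number \cite{Bo}, the orbits in question have
representatives in a fixed lattice. A lattice meets a closed orbit in finitely
many orbits of an arithmetic group \cite[Theorem 6.9]{BH}.

At each place $v$, the orbit map is a closed embedding of
$S_x(F_v)\backslash S(F_v)$. For almost all $v$, if $y_v^{-1}x$ is integral,
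the transporter from $x$ is an $S_x$-torsor over $O_v$ having an $F_v$-point.
Its finite \'etale quotient by $S_x^\circ$ has an $O_v$-point. By the theorems
of Lang and Hensel, so does the torsor. Thus $y_v\in S_x(F_v)S(O_v)$. Finally,
$S_x^\circ(\A)\backslash S_x(\A)$ is compact.
\end{proof}

\section{Asymptotics of truncated theta integrals}\label{sec:asym}

\para{Data and their measures.}
A \emph{datum} is a tuple $\dd=(L,\fa,W,\Y,\chi)$ as follows.
\begin{itemize}
\item $L$ is a standard Levi subgroup of $S$, and $\fa$ is a rational subspace
with $\fa_0^L\subset\fa\subset\fa_0$.
\item $W$ is a representation of $L$ over $F$, and $\chi\in X^*(L)\otimes\Q$.
\item $\Y\subset W$ is a closed $L$-stable cone over $F$ containing $0$. It is
\emph{saturated}: if $Z\in\fa$, if $x$ has weight $0$ for $Z$, and if $x'$ has
only positive weights, then $x+x'\in\Y$ if and only if $x\in\Y$.
\end{itemize}
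Put $\fc=\fa\cap\fa_L$ and $L_\fa=\{l\in L(\A)\mid\log_Ll\in\fc\}$. A
polynomial on $\fa$ is \emph{central} if it factors through the orthogonal
projection to $\fc$. The datum is \emph{degenerate} if some nonzero $r\in\fc$
acts trivially on $W$.

Put $\Theta_\ph(l)=\sum_{x\in\Y(F)}\ph(l^{-1}x)$. Define a measure
$\mu(\dd,\ph)$ on $\fa$ by
$$\int\psi\,d\mu(\dd,\ph)=\sum_Q\int_{M_Q(F)\backslash(M_Q)_\fa}\int_{[N_Q]}
\varepsilon_Q(m)\,\Theta_\ph(nm)\,
\big(e^{\chi-2\rho_Q^L}\psi\big)(\log_{M_Q}m)\,dn\,dm .$$
For central $p$ and $y\in\widehat H(\A)$, the integral we study is
$$I^\tau(\dd,\ph;p,y)=\int_{L(F)\backslash L_\fa}\Lambda^\tau(ly)\,
(pe^\chi)(\log_Ll)\,\Theta_\ph(l)\,dl .$$
By Lemma \ref{L:trunc}, for large $\tau$,
\begin{equation}\label{eq:Imu}
I^\tau(\dd,\ph;p,y)=\int_{K_L}\int_{\fa\cap\Pi(\tau,d(ky))}
p\;d\mu(\dd,\ph^k)\;dk .
\end{equation}

\para{Descent.}
Let $Z\in\fa$ be dominant for $L$, and let $u\ge0$. Let $MN$ be the parabolic
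subgroup of $L$ defined by $Z$. Let $W^0$ and $W^+$ be the sums of the weight
spaces with $w(Z)=u$ and $w(Z)>u$. Put
$$\ph_{Z,u}(x)=\int_{W^+(\A)}\ph(x+x')\,dx',\qquad
\dd_{Z,u}=\big(M,\ \fa,\ W^0,\ \Y\cap W^0,\ \chi+\det W^+-\det\Lie N\big).$$
The function
\begin{equation}\label{eq:const}
l\mapsto\sum_{x\in(\Y\cap W^0)(F)}\int_{W^+(\A)}\ph\big(l^{-1}(x+x')\big)\,dx'
\end{equation}
is left invariant under $M(F)N(\A)$. On $M(\A)$ it equals $|\det W^+|$ times
the theta series of $\ph_{Z,u}$.

Fix a simplicial fan whose support is the $L$-dominant cone of $\fa$, such that
all roots and weights have constant sign on each cone $C$. For $Z\in C$ and
$u=0$, denote the above objects by $M_C$, $N_C$, $W_C^0$, $W_C^+$, $\chi_C$ and
$\ph_C$. Let $\dd_C$ be $\dd_{Z,0}$ with $\fa$ replaced by $\fa\cap C^\perp$.
The span $\R C$ is central in $M_C$ and acts trivially on $W_C^0$, so
\begin{equation}\label{eq:product}
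\mu(\dd_{Z,0},\ph_C)=(e^{\chi_C}dZ\text{ on }\R C)\otimes\mu(\dd_C,\ph_C).
\end{equation}
Call $C$ \emph{critical} if $\chi_C$ vanishes on $C$. The zero cone is
critical, and $\dd_{\{0\}}=\dd$.

\para{Statements.}\label{S:results}

\begin{proposition}\label{P:conical}
The measure $\mu(\dd,\ph)$ is conical. In its decomposition, the cones and
exponents are independent of $\ph$. The negligible measures depend linearly on
$\ph$, and each of their exponential moments is bounded by a seminorm as in
Lemma \ref{L:Poisson}.
\end{proposition}

We may therefore define, for central $p$,
$$R(\dd,\ph)=R(\mu(\dd,\ph)),\qquad J(\dd,\ph)=\hol R(\dd,\ph),\qquad
j(\dd,\ph;p)=\int_{K_L}\la J(\dd,\ph^k),p\ra\,dk .$$
The number $j(\dd,\ph;1)$ is the \emph{regularized theta integral}. All three
objects vanish when $\dd$ is degenerate, since $\partial_r-\chi(r)$ then kills
the measure. We regard $J(\dd_C,\cdot)$ as a germ on $\fa_\C^*$ by restricting
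$\lambda$ to $\fa\cap C^\perp$.

\begin{proposition}\label{P:symbol}
With sums over the critical cones,
$$\sym\mu(\dd,\ph)=\sum_CJ(\dd_C,\ph_C)\cdot E_C,\qquad
R(\dd,\ph)=\sum_CJ(\dd_C,\ph_C)\,\hat E_C\quad\text{near }0 .$$
\end{proposition}

\begin{theorem}\label{T:poly}
The integral $I^\tau(\dd,\ph;p,y)$ has an expansion, uniformly for bounded
$\ph$ and $y$. Its polynomial part is
\begin{equation}\label{eq:poly}
\sum_{C\ \mathrm{critical}}\ \int_{K_L}
j\big(\dd_C,(\ph^k)_C;\,v_C(p;\tau,d(ky))\big)\,dk .
\end{equation}
The polynomial $v_C(p;\tau,d(ky))$ is central for $\dd_C$. It is unchanged when
$k$ is multiplied on the left by $K_{M_C}$. The term $C=0$ is $j(\dd,\ph;p)$.
\end{theorem}

The proofs occupy \S\S\ref{S:pf1}--\ref{S:pf3}.

\para{Proof of Proposition \ref{P:conical}.}\label{S:pf1}
Let $\kappa$ be a cone of the fan and $Q=M_\kappa N_\kappa$. Let $T_Q$ be the
projection of $T_0$ to $\fa_Q^L$. It suffices to treat the part of the $Q$-term
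carried by $T_Q+\kappa$.

Identify the faces of $\kappa$ with the sets $B$ of its generators. For
$Z=\sum x_rr\in\bar\kappa$, let $\Phi_B(Z)$ be the density at $T_Q+Z$ obtained
on replacing $\Theta_\ph$ by the function \eqref{eq:const} of the face $B$. The
true density is $\Phi_\emptyset$. We have
\begin{align*}
\Phi_B(Z+xr)&=e^{x\chi_r(r)}\Phi_B(Z)&&(r\in B),\\
\Phi_B(Z)-\Phi_{B\cup\{r\}}(Z)&=O(e^{-Nx_r+A|Z|})&&(r\notin B).
\end{align*}
The first line follows from the invariance of \eqref{eq:const}. Its exponent
$\chi_r(r)$, attached to the ray of $r$, does not depend on $B$. For the second
line, use \eqref{eq:Siegel} and apply Lemma \ref{L:Poisson} to
$(\ph^\omega)_B$ on $W_B^0$. This is possible because a weight which is nonzero
on $r$ keeps its sign on $\kappa$, so that $|w(Z)|\ge|w(r)|x_r$.

Now put $\Phi^I=\sum_{B\supset I}(-1)^{|B\smallsetminus I|}\Phi_B$, so that
$\Phi_\emptyset=\sum_I\Phi^I$. By the first line, $\Phi^I$ is an exponential in
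the $x_r$ with $r\in I$. When these vanish, the second line bounds it by
$e^{-Nx_r+A|Z|}$ for every $r\notin I$, and hence by $e^{-N'|Z|}$ for all $N'$.
Thus $\Phi^IdZ$ is the convolution of a negligible measure with an exponential
measure on the face $I$. \qed

\para{A local comparison.}

\begin{lemma}\label{L:compare}
Let $(Z_0,u_0)\in\fa\times\R_{\ge0}$ be nonzero. It has an open conical
neighbourhood $U$ such that, for every $N$, the integral
$$\int_{\{Z\mid(Z,u)\in U\}}e^{N(|Z|+u)}\
d\big|\mu(\dd,\ph^{[u]})-\mu(\dd_{Z_0,u_0},(\ph^{[u]})_{Z_0,u_0})\big|(Z)$$
is bounded for $u\ge0$ and bounded $\ph$. If $Z_0$ is not dominant, the second
measure is to be read as $0$.
\end{lemma}

\begin{proof}
The measure of $\dd$ lives on the dominant cone, which settles the last case.
Otherwise choose $U$ so that each function $\alpha(Z)$ or $w(Z)-u$ which is
nonzero at $(Z_0,u_0)$ keeps its sign on $U$, with absolute value at least
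$\epsilon(|Z|+|u|)$.

Let $MN$ be the parabolic subgroup of $Z_0$. Only strata with $Q\subset MN$
meet $U$. Outside a bounded part of $U$, the conditions defining the
$Q$-stratum of $L$ and the $(Q\cap M)$-stratum of $M$ agree. By
\eqref{eq:Siegel} and Lemma \ref{L:Poisson}, we can replace the theta series by
\eqref{eq:const} with an error $O(e^{-N(|Z|+u)})$. The hypothesis on $\Y$ in
that lemma holds by saturation. When $u_0>0$, saturation even gives
$W^0+W^+\subset\Y$. The integral over $[N]$ is then trivial, and the Jacobians
change $\chi$ as prescribed.
\end{proof}

\para{Proof of Proposition \ref{P:symbol}.}
We argue by induction on $\dim\fa$. Let $Z\in C\ne0$. By Lemmas \ref{L:compare}
and \ref{L:local}, the symbol of $\mu(\dd,\ph)$ agrees near $Z$ with that of
\eqref{eq:product}. The latter is zero if $C$ is not critical. Otherwise it is
the product of Lebesgue measure on $\R C$ and $\sym\mu(\dd_C,\ph_C)$.

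The cones $C'$ whose closure contains $C$ project to a fan for $\dd_C$. Descent
is transitive, and $\chi_{C'}=\chi_C$ on $C$. So $C'$ is critical if and only
if both $C$ and the projection of $C'$ are critical. The induction hypothesis
therefore gives the first formula near $Z$. Outside the dominant cone both
sides vanish.

It follows that
$\sym\mu(\dd,\ph)-\sum_{C\ne0}J(\dd_C,\ph_C)\cdot E_C$ is supported at the
origin. It is thus $g\cdot\delta_0$ for a formal power series $g$. Degree by
degree we get
$$R(\dd,\ph)=g+\sum_{C\ne0}J(\dd_C,\ph_C)\hat E_C .$$
Each term of the sum is a polar germ. Hence $g=J(\dd,\ph)$, and both formulas
follow. \qed

\para{Proof of Theorem \ref{T:poly}.}\label{S:pf3}
By \eqref{eq:Imu}, Lemma \ref{L:polytope} and Proposition \ref{P:conical}, the
expansion exists and is uniform. Its polynomial part is the pairing of the
symbol with $p\mathbf 1_\Pi$. The polytope is transverse to all the cones, so
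this pairing can be computed by smoothing $\mathbf 1_\Pi$. It therefore does
not depend on how the symbol is written. By Proposition \ref{P:symbol} it
equals
$$\sum_{C}\int_{K_L}\big\la J(\dd_C,(\ph^k)_C),\,v_C(p;\tau,d(ky))\big\ra\,dk .$$

The polynomial $v_C$ involves only the indices $\pi$ which are active at some
point of $\bar C\cap\Pi(1,0)$. For such $\pi$, \eqref{eq:facet} shows that
$P_\pi\supset M_CN_C$. So $\varpi_\pi$ vanishes on $\fa_0^{M_C}$, and $d_\pi$
is left invariant under $K_{M_C}$. This proves the two properties of $v_C$.
Averaging over $K_{M_C}$ gives \eqref{eq:poly}. For $C=0$ we have $v_C=p$,
since $0$ is interior to $\Pi(1,0)$. \qed

\begin{corollary}\label{C:zero}
Let $W=0$ and $\ph(0)=1$. If $\chi$ is nonzero on $\fc$, the polynomial part of
$I^\tau(\dd,\ph;p,y)$ is zero. Otherwise it equals, for large $\tau$,
$$\vol([L]^1)\int_{\fc\cap\Pi(\tau,d(y))}p(Z)\,dZ .$$
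If $\fc=0$, then $j(\dd,\ph;1)=\vol([L]^1)$.
\end{corollary}

\begin{proof}
If $\fc=0$, the measure has mass $\vol([L]^1)$ and decreases exponentially. So
$R$ is its Laplace transform near $0$, which gives the last assertion.

In general, $\dd_C$ is degenerate unless $C$ spans $\fc\oplus\fa_{M_C}^L$. Such
a cone is critical only if $\chi$ vanishes on $\fc$ and $\det\Lie N_C=0$, that
is, $M_C=L$. Now apply \eqref{eq:poly}.
\end{proof}

\section{Homogeneity and the vertex formula}\label{sec:vertex}

\para{Statement of the result.}
Let $L^\fa$ be the identity component of the common kernel of the
$F$-characters of $L$ which vanish on $\fa$. Thus $L^\fa(\A)\subset L_\fa$. The
null cone of $L^\fa$ in $W$ is saturated. Call $\dd$ \emph{finite} if $L^\fa$
has finitely many geometric orbits in $\Y$.

A \emph{vertex} of $\dd$ is a dominant point $v\in\fa$ such that
$\dd_v:=\dd_{v,1}$ is nondegenerate. Equivalently, $v$ is an intersection of
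hyperplanes $\alpha=0$ and $w=1$ in $\fa$. Put $\ph_v=\ph_{v,1}$. By
saturation, the cone $\Y\cap W^0$ of the datum $\dd_v$ is the whole linear
space $W^0$.

\begin{theorem}\label{T:vertex}
If $\dd$ is finite, then for all Schwartz functions $\ph$ and all central $p$,
$$j(\dd,\ph;p)=\sum_{v}\int_{K_L}j\big(\dd_v,(\ph^k)_v;p\big)\,dk .$$
\end{theorem}

The proof is in \S\ref{S:pfvertex}, after two propositions.

\para{Homogeneity.}

\begin{lemma}\label{L:hered}
If $\dd$ is finite, so is every $\dd_C$.
\end{lemma}

\begin{proof}
Let $A\subset L^\fa$ be the split torus with cocharacter space $\R C$, so that
$W_C^0=W^A$. Let $x$ be a point of $W^A$ in an orbit $\mathcal O\subset\Y$.
Take $A$-invariants in the surjection $\Lie L^\fa\to T_x\mathcal O$. This shows
that the centralizer of $A$ in $L^\fa$ has open orbits in $\mathcal O^A$, hence
finitely many. That centralizer is $A\cdot M_C^{\fa\cap C^\perp}$, and $A$ acts
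trivially.
\end{proof}

Let $\mathcal E\ph=\frac{d}{du}\ph^{[u]}|_{u=0}$ be the Euler operator.

\begin{proposition}\label{P:homog}
Let $\dd$ be finite and $n\ge0$. There is a nonzero polynomial $q$ such that
$j(\dd,q(\mathcal E)\ph;p)=0$ for all $\ph$ and all central $p$ of degree at
most $n$. In particular, $u\mapsto j(\dd,\ph^{[u]};p)$ is an exponential
polynomial.
\end{proposition}

\begin{proof}
We use induction on $\dim\fa$, and then on $n$. The operator $\mathcal E$
commutes with $L(\A)$, and $(\mathcal E\ph)_C=(\mathcal E-\dim W_C^+)\ph_C$.
The polynomials $v_C$ have degree at most $n+\dim\fa$. By Lemma \ref{L:hered}
and the induction hypotheses, there is $q_1\ne0$ such that, on the functions
$q_1(\mathcal E)\ph$,
\begin{itemize}
\item the terms $C\ne0$ of \eqref{eq:poly} vanish, for every $y$ and every $p$
of degree at most $n$;
\item $j(\dd,\cdot\,;p')$ vanishes whenever $\deg p'<n$.
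\end{itemize}
Put $T(\ph)=j(\dd,q_1(\mathcal E)\ph;p)$. For $y\in L_\fa$, a change of
variables gives
$$I^\tau(\dd,\ph;p,y)=e^{-\chi(\log_Ly)}\,
I^\tau\big(\dd,\ph^{y^{-1}};p(\cdot-\log_Ly),1\big).$$
Apply this to $q_1(\mathcal E)\ph$ and take polynomial parts. We get
$T(\ph^{y^{-1}})=e^{\chi(\log_Ly)}T(\ph)$.

Fix the finite component of $\ph$. Then $T$ is a tempered distribution on
$W(F_\infty)$, supported in $\Y(F_\infty)$. It transforms by a fixed character
under $L^\fa(F_\infty)$. By Proposition \ref{P:conical} and (H1), its order is
at most some $n_0$ which is independent of the finite component.

The space $\mathcal V$ of all distributions with these properties is
finite-dimensional. Indeed, $\Y(F_\infty)$ is a finite union of orbits. Filter
$\mathcal V$ by supports, and then by transverse order along each orbit. There
are finitely many graded pieces. Each embeds in the space of relatively
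invariant generalized sections of a homogeneous vector bundle of finite rank.
Such a section is smooth and is determined by its value at one point.

Since $\mathcal V$ is stable under dilations, there is $q_2\ne0$ such that the
transpose of $q_2(\mathcal E)$ kills it. Take $q=q_1q_2$.
\end{proof}

\para{Large dilations.}
For a vertex $v$, let $\chi_v$ be the character of $\dd_v$ and $W_v^+$ the
corresponding space $W^+$. Put $c_v=\chi_v(v)-\dim W_v^+$.

\begin{proposition}\label{P:dilate}
For any datum $\dd$ there is a product $D$ of affine forms such that
$$D(-\lambda)\Big(R(\dd,\ph^{[u]})(\lambda)
-\sum_ve^{u(\la\lambda,v\ra+c_v)}R(\dd_v,\ph_v)(\lambda)\Big)$$
is entire, and is $O(e^{-Nu})$ for every $N$ as $u\to+\infty$. The bound is
uniform for bounded $\lambda$ and $\ph$.
\end{proposition}

\begin{proof}
There are finitely many data $\dd_{Z,u}$ with $(Z,u)\ne0$. They are all
degenerate, except on the rays through the points $(v,1)$. Choose $D$ which
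annihilates the measures of the degenerate ones. Require also that $D$ turn the
measures of $\dd$ and of the $\dd_v$ into sums of derivatives of negligible
measures.

Cover the unit half-sphere of $\fa\times\R_{\ge0}$ by finitely many
neighbourhoods from Lemma \ref{L:compare}, including those of the points
$(v,1)$. Take a subordinate smooth partition of unity $(\psi_i)$, homogeneous
of degree $0$. We may arrange that the function $\psi_v$ attached to $(v,1)$
equals $1$ near its ray. For $u\ge1$, the derivatives of $\psi_i(\cdot,u)$ are
uniformly bounded.

By Lemma \ref{L:compare}, in $\psi_i(\cdot,u)D\mu(\dd,\ph^{[u]})$ we may
replace the measure by its local model. This changes the Laplace transform by
$O(e^{-Nu})$. The model is killed by $D$ unless it belongs to a vertex $v$. In
that case $v$ is central for $\dd_v$ and acts with weight $1$, so the model is
$$\mu(\dd_v,(\ph^{[u]})_v)=e^{uc_v}\,\delta_{uv}*\mu(\dd_v,\ph_v).$$
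Now $\psi_v(\cdot,u)=1$ on a ball of radius $\epsilon u$ about $uv$. So
removing $\psi_v$ costs a further $O(e^{-Nu})$. We conclude by
\eqref{eq:Laplace}.
\end{proof}

\para{Proof of Theorem \ref{T:vertex}.}\label{S:pfvertex}
Apply $\la\hol(\cdot),p\ra$ to Proposition \ref{P:dilate} and average over
$K_L$. By (H1),
$$j(\dd,\ph^{[u]};p)=\sum_ve^{uc_v}\int_{K_L}
\big\la\hol\big(e^{u\la\lambda,v\ra}R(\dd_v,(\ph^k)_v)\big),p\big\ra\,dk
+O(e^{-Nu}),$$
and each integral is a polynomial in $u$. By Proposition \ref{P:homog}, the
error is an exponential polynomial. It is $O(e^{-Nu})$ for all $N$, so it
vanishes identically. Set $u=0$, and average over the maximal compact subgroup
of the Levi subgroup of $v$. \qed

\section{A calculation with zeta integrals}\label{sec:zeta}

\para{The data attached to faces.}\label{S:facedata}
In this section $(G,\theta)$ is as in \S\ref{S:problem}, and we take $S=H$ and
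$W=\fg_1$. The scalar product on $\fa_0$ comes from the invariant form
$B(x,y)=\operatorname{tr}_V(xy)$. Let $\N\subset W$ be the cone of nilpotent
elements. It is saturated, as one sees on characteristic polynomials. It has
finitely many orbits \cite{Vi}. So
$$\nn=(S,\fa_0,W,\N,0)$$
is a finite datum.

Use the notation of \S\ref{S:faces}. The direction $\fz_\xi$ of a face $\xi$ is
the subspace of $\fa_{L_\xi}$ acting trivially on $W_\xi$. Thus $\xi$ is
critical if and only if $\chi_\xi$ vanishes on $\fz_\xi$. Put
$$\dd_\xi=(L_\xi,\fz_\xi^\perp,W_\xi,W_\xi,\chi_\xi).$$

\begin{lemma}\label{L:trans}
\begin{enumerate}
\item Let $C$ be a critical cone of $\nn$, and $v$ a vertex of $\nn_C$. Then
$(\nn_C)_v=\dd_\xi$ and $(\ph_C)_v=\ph_\xi$, for a critical face $\xi$ with
direction $\R C$.
\item Let $\xi$ be a critical face, and $C$ a critical cone of $\dd_\xi$. Then
either $(\dd_\xi)_C$ is degenerate, or $(\dd_\xi)_C=\dd_{\xi'}$ and
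$(\ph_\xi)_C=\ph_{\xi'}$, for a critical face $\xi'$ with direction
$\fz_\xi\oplus\R C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Z\in C$. In 1, take the face of $tZ+v$ for large $t$. In 2, take the face
of $Z_0+\epsilon Z$, with $Z_0\in\xi$ and $\epsilon>0$ small. The groups,
spaces, characters and descents are then the stated ones.

The direction of the new face contains the stated subspace, with equality
exactly when the datum is nondegenerate. Each descent changes the character by
roots and weights which vanish on the directions already removed. So the new
character vanishes on the stated subspace.
\end{proof}

\para{The open orbit.}
Fix a face $\xi$ with $W_\xi\ne0$. Until the end of the section, write
$\dd_\xi=\dd=(L,\fa,W,W,\chi)$, $\fz=\fz_\xi$ and $\beta=\beta_\xi$. The
rational vector $\beta\in\fc$ acts on $W$ with weight $1$. Put
$\fa'=\fa\cap\beta^\perp$ and $L'=L^{\fa'}$. Let $W^\circ$ be the set of
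$x\in W$ belonging to an $\mathfrak{sl}_2$-triple $(x,2\beta,y)$.

The next lemma is a form of the known semistability of the Jacobson--Morozov
grading. We include its proof.

\begin{lemma}\label{L:PV}
The set $W\smallsetminus W^\circ$ is the null cone of $L'$, and is a finite
union of $L'$-orbits. If $W^\circ\ne\emptyset$, it is the open $L$-orbit. Its
stabilizers are then reductive, with Lie algebras orthogonal to $\beta$.
Moreover $W^\circ=\{\Delta\ne0\}$, for a homogeneous relative invariant
$\Delta\in F[W]$ whose character is $2B(\beta,\cdot)$.
\end{lemma}

\begin{proof}
For $i\in\mathbb Z$, let $\fl_i$ be the set of $Y\in\fg_{i\bmod m}$ with
$[\fz,Y]=0$ and $[\beta,Y]=iY$. The algebra $\bigoplus\fl_i$ is the fixed
algebra of a diagonalizable group of automorphisms, so it is reductive. We have
$\fl_0=\Lie L$ and $\fl_1=W$. The algebra $\Lie L'$ is the orthogonal of
$\beta$ and $\fz$ in $\fl_0$.

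We work over $\bar F$. By \cite{Vi}, $L$ has finitely many orbits in $W$. By
the graded Jacobson--Morozov theorem, each $x\in W$ lies in a triple $(x,h,y)$
with $h\in\fl_0$ and $y\in\fl_{-1}$; for $x=0$ take the zero triple. The
element $z=\beta-h/2$ commutes with the triple, and so does $\fz$. Since
$h=[x,y]$, both are orthogonal to $h$. Hence
$$B(z,\fz)=0,\qquad B(z,\beta)=B(z,z).$$
The element $z$ is semisimple with rational eigenvalues on $V$. So it is a
rational cocharacter of $L$, and $B(z,z)>0$ unless $z=0$.

If $x\notin W^\circ$, then $z\ne0$. The element
$\beta-B(\beta,\beta)B(z,z)^{-1}z$ is a rational cocharacter of $L'$ acting on
$x$ with weight $1$. So $x$ is in the null cone. Also $\fl_0$ is spanned by
$\Lie L'$, $\fz$ and $z$, and the last two kill $x$. Hence $L'x=Lx$.

If $x\in W^\circ$, we may take $h=2\beta$. The representation theory of
$\mathfrak{sl}_2$ gives $[\fl_0,x]=\fl_1$. It also shows that the centralizer
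of $x$ in $\fl_0$ is that of the triple, which is reductive and orthogonal to
$h$. Let $V_j$, for $j\in\frac12\mathbb Z$, be the eigenspaces of $\beta$ on
$V$. Put
$$\Delta(x)=\prod_{j>0}\det\big(x^{2j}:V_{-j}\to V_j\big)^{2j}.$$
This polynomial has character $2B(\beta,\cdot)$ and does not vanish on
$W^\circ$. It is $L'$-invariant, so it vanishes on the null cone.
\end{proof}

Put $\Delta=0$ if $W^\circ$ is empty, and introduce the data
$$\dd'=(L,\fa',W,W,\chi),\qquad\dd''=(L,\fa',W,\{\Delta=0\},\chi).$$
The datum $\dd''$ is finite.

\para{Definition of the zeta integrals.}\label{S:zeta}
Fix a truncation function for $\widehat H=L$, built with $K_L$ and the standard
parabolic subgroups. For $x\in W^\circ(F)$, let $S_x$ be its connected
stabilizer in $L$, and $\iota(x)$ the index of $S_x(F)$ in its stabilizer in
$L(F)$. Let $\fb_x\subset\fa_{S_x}$ be the orthogonal of $\fz$. By Lemma
\ref{L:PV}, the group $S_x'=S_x(\A)\cap L_{\fa'}$ is defined by the condition
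$\log_{S_x}\in\fb_x$.

Let $p$ be central for $\dd'$, and let $y\in L_{\fa'}$. If $\chi$ is nonzero on
$\fb_x$, put $v_x(y;p)=0$. Otherwise let $v_x(y;p)$ be the value at $\tau=0$ of
the polynomial
$$\int_{\fb_x\cap\Pi(\tau,d(y))}p\big(\log_L(e^Zy)\big)\,dZ,$$
where $\Pi$ and $d$ refer to the inclusion $S_x\subset L$. For
$\ph\in C_c^\infty(W(\A))$ put
\begin{align*}
O(\ph;p)&=\sum_{x\in L(F)\backslash W^\circ(F)}\frac{\vol([S_x]^1)}{\iota(x)}
\int_{S_x'\backslash L_{\fa'}}\ph(y^{-1}x)\,e^{\chi(\log_Ly)}\,v_x(y;p)\,dy,\\
\zeta_\xi(\ph,s;p)&=|\beta|\int_\R e^{u(s+\chi(\beta))}\,O(\ph^{[-u]};p)\,du .
\end{align*}
When every $\fb_x$ is zero and $p=1$, this is the usual zeta integral of the
theta series of the open orbit over $L(F)\backslash L_\fa$. If $\xi$ is not
regular, $\zeta_\xi=0$. For a face with $W_\xi=0$ we simply put
$\zeta_\xi(\ph,s;1)=\vol([L_\xi]^1)\ph(0)$.

\begin{lemma}\label{L:O}
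The sum defining $O(\ph;p)$ is finite, and its integrands have compact support.
It is the value at $\tau=0$ of the polynomial part of
$I^\tau(\dd',\ph;p,1)-I^\tau(\dd'',\ph;p,1)$.
\end{lemma}

\begin{proof}
Suppose $\ph(y^{-1}x)\ne0$, with $y\in L_{\fa'}$ and $x\in W^\circ(F)$.
Translate $x$ and $y$ by $L(F)$ and use \eqref{eq:Siegel}. We may then assume
that the character of $\Delta$ maps $y$ into a fixed compact subset of
$\A^\times$. So $\Delta(x)$ lies in a finite subset of $F^\times$. Hence
$y^{-1}x$ lies in a fixed compact subset of $W^\circ(\A)$.

The map $x\mapsto(x,\Delta(x)^{-1})$ makes $W^\circ$ a closed orbit, so Lemma
\ref{L:closed} applies. Since $S_x(\A)=S_x'\times e^{\fz}$, it gives the first
assertion. For the second, unfold the sum over $W^\circ(F)$ and apply Corollary
\ref{C:zero} to each $S_x$.
\end{proof}

\para{Statement of the result.}

\begin{theorem}\label{T:zeta}
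\begin{enumerate}
\item The integral $\zeta_\xi(\ph,s;p)$ converges for $\Re s\ll0$. It extends
to a meromorphic function on $\C$ with finitely many poles.
\item Let $\xi$ be critical and $p$ central for $\dd_\xi$. As a function of
$\ph\in C_c^\infty(\fg_1(\A))$, the number $j(\dd_\xi,\ph_\xi;p)$ is a finite
linear combination of the
$$\int_{K_{L_\xi}}\zeta_{\xi'}^{[n]}\big((\ph^k)_{\xi'};p'\big)\,dk,$$
where $\xi'$ is a critical regular face whose closure contains $\xi$. The
coefficients depend only on $p$, on the roots and weights with their
multiplicities, on the scalar product and on the truncation data.
\end{enumerate}
\end{theorem}

\para{A Mellin transform.}\label{S:Mellin}
Write $\lambda=(s,\lambda')$, with $s=\la\lambda,\beta\ra$ and
$\lambda'=\lambda|_{\fa'}$. For $p$ central for $\dd'$ put
$$h(\dd,\ph;s,p)=\int_{K_L}
\big\la\hol_{\lambda'}R(\dd,\ph^k)(s,\lambda'),\,p\big\ra\,dk .$$
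The function $R$ is an entire function divided by a product of affine forms.
Those which vanish identically for $\lambda'=0$ are of the form
$\la\lambda',r\ra$ with $r\in\fa'$. So $h$ is meromorphic in $s$, with finitely
many poles.

\begin{lemma}\label{L:Mellin}
For compactly supported $\ph$ and $\Re s\ll0$,
$$h(\dd,\ph;s,p)=|\beta|\int_\R e^{u(s+\chi(\beta))}
\big(j(\dd',\ph^{[-u]};p)-j(\dd'',\ph^{[-u]};p)\big)\,du .$$
The same holds for $\dd_C,\dd'_C,\dd''_C$, for every cone $C$ of a fan of
$\dd'$.
\end{lemma}

\begin{proof}
Since $\Theta_\ph(le^{u\beta})=\Theta_{\ph^{[-u]}}(l)$, we have
$$\mu(\dd,\ph)=|\beta|\int_\R e^{u\chi(\beta)}\,
\delta_{u\beta}*\mu(\dd',\ph^{[-u]})\,du .$$
Split this as $\mu_++\mu_-$ according to the sign of $u$. Both parts are
conical, by \S\ref{S:pf1} applied to a fan which refines the hyperplane $\fa'$.
Accordingly $h=h_++h_-$, with $h_\pm$ meromorphic.

Choose an operator $D$ on $\fa'$ which turns the measures of $\dd'$ into sums
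of derivatives of negligible measures. Each seminorm of $\ph^{[-u]}$ grows at
most exponentially in $|u|$. So the Laplace transform of $D\mu_\pm$ converges
for $|\lambda'|<1$ and $\pm\Re s\ll0$. By \eqref{eq:Laplace} and (H1), in that
range
$$h_\pm=|\beta|\int_{\pm u>0}e^{u(s+\chi(\beta))}j(\dd',\ph^{[-u]};p)\,du .$$

By Proposition \ref{P:homog}, $j(\dd'',\ph^{[-u]};p)$ is an exponential
polynomial in $u$. Its transforms over the two half-lines are opposite rational
functions of $s$. We may therefore subtract it from both integrands.

The difference vanishes for $u\ll0$. Indeed, for $l\in L_{\fa'}$ and
$x\in W^\circ(F)$ we have $|\Delta(e^{-u}l^{-1}x)|=e^{-u\deg\Delta}$, while
$|\Delta|$ is bounded on the support of $\ph$. So the integral of the
difference over $u<0$ is entire in $s$, and the formula follows.

The argument applies unchanged to $C$, because $\dd''_C$ is finite by Lemma
\ref{L:hered}.
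\end{proof}

\para{Proof of Theorem \ref{T:zeta}.}
If $W_\xi=0$, both assertions follow from Corollary \ref{C:zero}. Suppose
$W_\xi\ne0$.

Apply Theorem \ref{T:poly} to $\dd'$ and $\dd''$, with the same fan and with
$y=1$. The indices $\pi$ that occur in $v_C$ have $P_\pi$ standard, so
$d_\pi(k)=0$ for them. Put $p_C=v_C(p;0,0)$. We also have
$$(\ph^{[-u]})_C=e^{u\dim W_C^+}(\ph_C)^{[-u]},\qquad
\chi_C(\beta)=\chi(\beta)+\dim W_C^+.$$
Lemmas \ref{L:O} and \ref{L:Mellin} now give
\begin{equation}\label{eq:zh}
\zeta_\xi(\ph,s;p)=h(\dd,\ph;s,p)+\sum_{C\ne0}\int_{K_L}
h\big(\dd_C,(\ph^k)_C;s,p_C\big)\,dk,
\end{equation}
where $C$ runs over the critical cones of $\dd'$. This proves assertion 1.

Next, insert the second formula of Proposition \ref{P:symbol} in the definition
of $h$, for small $s\ne0$. Let $u$ be the linear form on $\fa$ which vanishes
on $\fa'$ and equals $1$ at $\beta$. The zero cone contributes
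$$\sum_{n\ge0}\frac{s^n}{n!}\,j(\dd,\ph;u^np).$$

For a critical cone $C\ne0$ of $\dd$ and $n\in\mathbb Z$, consider the linear
form
$$g\longmapsto\text{the coefficient of $s^n$ in }
\la\hol_{\lambda'}(g\hat E_C),p\ra$$
on holomorphic germs $g$ on $(\fa\cap C^\perp)^*_\C$. By (H1) it involves
finitely many Taylor coefficients of $g$. So it is $\la g,p_{C,n}\ra$ for a
polynomial $p_{C,n}$.

This polynomial is central for $\dd_C$. Indeed, let $r\in\fa_0^{M_C}$. Then $r$
lies in $\fa'$, is orthogonal to $C$, and satisfies $\partial_rp=0$. By (H2),
the linear form kills $\la\lambda,r\ra g$ for every $g$. Hence
$\partial_rp_{C,n}=0$.

Consequently the coefficient of $s^n$ in $h(\dd,\ph;s,p)$ is
\begin{equation}\label{eq:hj}
\frac1{n!}\,j(\dd,\ph;u^np)+\sum_{C\ne0}\int_{K_L}
j\big(\dd_C,(\ph^k)_C;p_{C,n}\big)\,dk,
\end{equation}
where the first term is absent for $n<0$.

Now let $\xi$ be critical. In \eqref{eq:zh} and \eqref{eq:hj}, degenerate data
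contribute nothing. By Lemma \ref{L:trans}, the other $\dd_C$ are the data of
critical faces of larger dimension whose closures contain $\xi$. Apply
\eqref{eq:hj} to every term of \eqref{eq:zh}. This shows that
$$j(\dd_\xi,\cdot\,;u^np)-n!\,\zeta_\xi^{[n]}(\cdot\,;p)$$
is a finite sum of averaged terms $j$ attached to such larger faces. The
products $u^np$ span the central polynomials of $\dd_\xi$. Assertion 2 follows
by descending induction on $\dim\xi$.

The recursion uses only the polynomials $p_C$ and $p_{C,n}$. These are computed
from the fans, the polytopes and the projection $\hol$. \qed

\section{The fine expansion}\label{sec:fine}

\para{Statement of the main result.}
We return to the notation of the introduction. For a semisimple
$\gamma\in X(F)$, the centralizer of $\gamma$ in $G$ is $\theta$-stable and has
reductive identity component. We apply Section \ref{sec:zeta} to it. This gives
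the group $S$, the space $W$ and the datum $\nn$. Fix representatives of
$S(\A)\backslash H(\A)$ by a Borel section which maps compact sets to
relatively compact sets.

For a face $\xi$, the space $W_\xi+W_\xi^+$ is irreducible and lies in $\N$. So
a unique geometric orbit $\mathcal O_\xi\subset\N$ meets it in a dense subset.

\begin{theorem}\label{T:fine}
Let $f\in C_c^\infty(X(\A))$.
\begin{enumerate}
\item Only finitely many $H(F)$-classes $\gamma$ have $I^\tau_\gamma(f)\ne0$
for some $\tau$. Each $I_\gamma^\tau(f)$ has an expansion.
\item Its polynomial part is given by \eqref{eq:fine}. The finite set of
triples $(\xi,n,p)$ and the polynomials $c_{\xi,n,p}$ are independent of $f$.
They are determined by the roots of $S$, the weights of $W$ (both with
multiplicities), the scalar product and the truncation data.
\item The terms of $\xi$ depend only on the values of the functions
$f_\gamma^g$ on the adelic points of the closure of $\mathcal O_\xi$.
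\item If no face of positive dimension is critical, then $J_\gamma^\tau(f)$ is
independent of $\tau$, and
$$J_\gamma^\tau(f)=\frac1{\iota(\gamma)}\sum_{v\ \mathrm{regular\ vertex}}\
\int_{S(\A)\backslash H(\A)}\int_K
\zeta_v\big((f_\gamma^{ky})_v,0;1\big)\,dk\,dy .$$
\end{enumerate}
\end{theorem}

\para{Semisimple descent.}
The following lemma is Richardson's tangent space argument.

\begin{lemma}\label{L:Rich}
A semisimple conjugacy class of $GL(V)$ in $\End(V)$ meets $X$ in finitely many
geometric $H$-orbits, and they are closed.
\end{lemma}

\begin{proof}
It suffices to show that every orbit is open in the intersection. For this we
show that a vector tangent at $x$ to both $X$ and the class is tangent to the
$H$-orbit. By projecting along a $G$-stable complement of $\fg$, we may assume
that the vector is produced by some $Z\in\fg$.

In case (b), replace $Z$ by its component in $\fg_0$. In case (a), the vector
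is $xY$ with $Y=(\Ad x^{-1}-1)Z$. Tangency to $X$ means
$Y=-\Ad(x^{-1})\theta Y$. The right side equals $(\Ad x^{-1}-1)\theta Z$. So we
may replace $Z$ by $(Z+\theta Z)/2$.
\end{proof}

Suppose that $f(h^{-1}xh)\ne0$ with $x\in X(F)$. The characteristic polynomial
of $x$ on $V$ is rational and lies in a compact set, so it takes finitely many
values. For each of them, the semisimple part $\gamma$ is a fixed polynomial in
$x$. Thus $h^{-1}\gamma h$ lies in a fixed compact set.

By Lemmas \ref{L:Rich} and \ref{L:closed}, only finitely many classes $\gamma$
occur. For each one, $h$ stays in a compact subset of $S(\A)\backslash H(\A)$.

By uniqueness of the Jordan decomposition, the elements of $X(F)$ with
semisimple part $\gamma$ are the $\gamma\exp Y$ in case (a), and the
$\gamma+Y$ in case (b), with $Y\in\N(F)$. Unfolding gives
\begin{equation}\label{eq:descent}
I_\gamma^\tau(f)=\frac1{\iota(\gamma)}\int_{S(\A)\backslash H(\A)}
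I^\tau(\nn,f_\gamma^y;1,y)\,dy,
\end{equation}
where $y$ runs over a relatively compact set independent of $\tau$.

Here $f_\gamma^y$ has to be extended from $\N(\A)$ to $W(\A)$. Extend $f$ to
$\End(V)(\A)$, replace $\exp$ by its Taylor polynomial of degree $\dim V$, and
multiply by a fixed cutoff function. This gives a bounded family in
$C_c^\infty(W(\A))$. Neither \eqref{eq:descent} nor the descents
$(f_\gamma^y)_\xi$ depend on the extension.

\para{Proof of Theorem \ref{T:fine}.}
By \eqref{eq:descent} and the uniformity in Theorem \ref{T:poly}, the expansion
exists. This proves assertion 1. Since $(f_\gamma^y)^k=f_\gamma^{ky}$, the
polynomial part is
$$\frac1{\iota(\gamma)}\sum_{C\ \mathrm{critical}}
\int_{S(\A)\backslash H(\A)}\int_K
j\big(\nn_C,(f_\gamma^{ky})_C;v_C(1;\tau,d(ky))\big)\,dk\,dy .$$
Expand $v_C$ in a basis of central polynomials. Its coefficients are
polynomials in $\tau$ and $d(ky)$.

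The datum $\nn_C$ is finite by Lemma \ref{L:hered}. Theorem \ref{T:vertex} and
Lemma \ref{L:trans} therefore replace $j(\nn_C,\cdot)$ by a sum of terms
$j(\dd_\xi,\cdot)$ with $\xi$ critical. Theorem \ref{T:zeta} replaces those by
Laurent coefficients of zeta integrals. Both steps introduce averages over
subgroups of $K_{M_C}$. These are absorbed in the integral over $K$, because
$v_C$ is left invariant under $K_{M_C}$. We obtain \eqref{eq:fine}, which is
assertion 2.

Assertion 3 holds because $W_\xi+W_\xi^+$ lies in the closure of
$\mathcal O_\xi$.

Finally, suppose that only vertices are critical. By Lemma \ref{L:trans} and
Theorem \ref{T:vertex}, the terms $C\ne0$ above vanish. So do the terms $C\ne0$
of \eqref{eq:zh} and \eqref{eq:hj}. Hence each $\zeta_v$ is holomorphic at $0$,
and $j(\dd_v,\cdot\,;1)=\zeta_v(\cdot,0;1)$. This gives assertion 4. \qed

\para{An example.}
Take $G=SL(3)$ and $H$ the split group $SO(3)$, with $\gamma=1$. Then $W$ is
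the space of binary quartic forms. Its weights are $i\alpha$ for $|i|\le2$,
with weight vectors $e_i$. The vertices are the points where
$\alpha=0,\frac12,1$, and all three are regular.

On the three open intervals, $\chi_\xi$ equals $-\alpha$, $\alpha$ and
$2\alpha$. None of them is critical. Let $\ph$ be the $K$-average of
$f\circ\exp$. Assertion 4 gives
$$J_1^\tau(f)=\vol([H])f(1)
+\int_{F^\times\backslash\A^\times}\sum_{x\in F^\times}\ph(a^2xe_2)\,|a|\,da
+\int_{\A^\times}\int_\A\ph(ae_1+xe_2)\,|a|^{-1}\,dx\,da .$$
The measure $da$ is normalized as in \S\ref{S:red}, and both integrals are
defined by analytic continuation in the exponent of $|a|$. The three terms
belong to the zero, minimal and regular orbits. The second is a combination of
Tate integrals at $\frac12$, twisted by characters of order at most $2$. The
third is a Tate integral at $-1$.

\end{document}
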